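\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathsf d}
\newcommand{\mf}{\mathcal{MF}}
\newcommand{\pmf}{\mathcal{PMF}}
\newcommand{\ue}{\mathcal{UE}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\tw}{\operatorname{tw}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Sharp dimension drop]{The sharp rate of dimension drop for harmonic measures on the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

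\begin{abstract}
Gadre proved that the harmonic measure of a finitely supported non-elementary random walk on the mapping class group is singular to Lebesgue measure on $\pmf$. We show that if the steps have word length at most $R$, then the harmonic measure has codimension at least $c/R$, with $c$ independent of the walk, and that the order $1/R$ is optimal. The bound comes from an inequality between dimension, drift and twisting that holds for every non-elementary walk, with no moment assumption. In particular, a finite first moment in the word metric forces the dimension to drop.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $\Sigma$ be an orientable surface of genus $\mathsf g$ with $\mathsf m$ punctures, where $3\mathsf g-3+\mathsf m\ge1$. Its mapping class group $G$ acts on the Teichm\"uller space $T(\Sigma)$ and on the Thurston boundary $\pmf$, a piecewise linear sphere of dimension $\dd=6\mathsf g-7+2\mathsf m$. Train track charts determine a Lebesgue measure class on $\pmf$, as well as Hausdorff and packing dimensions. The dimension of a probability measure is the least Hausdorff dimension of a set of full measure. We fix a finite generating set of $G$ and write $|g|$ for word length.

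Call a probability distribution $\mu$ on $G$ \emph{non-elementary} if the group generated by its support contains two independent pseudo-Anosov elements. By Kaimanovich and Masur \cite{KM}, the random walk driven by such a $\mu$ converges to $\pmf$. The law $\nu$ of its limit is the harmonic measure. Gadre \cite{Gad} proved that $\nu$ is singular to the Lebesgue class if $\mu$ has finite support. We determine, up to a constant factor, how close to full dimension such a measure can come.

\begin{theorem}\label{range}
Let $\dd(R)$ be the supremum of $\dim\nu$ over all non-elementary distributions supported on $\{g:|g|\le R\}$. There are constants $0<c<C$ such that for all large $R$,
\[
\dd-\frac CR\ \le\ \dd(R)\ \le\ \dd-\frac cR .
\]
\end{theorem}

The weights of $\mu$ are arbitrary here. For example, almost all of the mass may sit on a reducible subgroup.

The upper bound is a special case of a statement about all distributions. Fix a point $X\in T(\Sigma)$ and a complete marking $\bb$. Put $L(g)=d_T(X,gX)$, where $d_T$ is the Teichm\"uller metric, and let $d_\alpha$ be the distance between projections to the annulus with core curve $\alpha$. Define
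\[
\ell=\lim_{k\to\infty}\frac1k\sum_g\mu^{*k}(g)L(g)\in(0,\infty],
\qquad
\tau(R)=\sum_g\mu(g)\,\#\{\alpha: d_\alpha(\bb,g\bb)\ge R\}.
\]
So $\ell$ is the drift, and $\tau(R)$ is the expected number of twists of size at least $R$ in one step.

\begin{theorem}\label{main}
There is a constant $c>0$, and for each $R\ge1$ a Borel set $Z_R\subset\pmf$ of packing dimension at most $\dd-c/R$, such that $\nu(Z_R)=1$ for every non-elementary $\mu$ with $\tau(R)<c\,\ell/R$. Consequently every non-elementary $\mu$ satisfies
\begin{equation}\label{ineq}
(\dd-\dim\nu)+\frac{\tau(R)}{\ell}\ \ge\ \frac cR\qquad\text{whenever $R\ge1$ and $\tau(R)<\infty$.}
\end{equation}
\end{theorem}

The hypothesis concerns a single scale $R$, and the drift may be infinite. The inequality is sharp up to the constant when either of its two terms vanishes; see Section~\ref{Sharp}.

\begin{corollary}\label{moment}
If $\mu$ is non-elementary and $\sum\mu(g)|g|<\infty$, then $\dim\nu<\dd$. If moreover $m_p=\sum\mu(g)|g|^p$ is finite for some $p>1$, then $\dim\nu\le\dd-c_p(\ell/m_p)^{1/(p-1)}$, where $c_p>0$ does not depend on $\mu$.
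\end{corollary}

\subsection{Earlier work:}
Guivarc'h and Le Jan \cite{GL} detected singularity on the modular surface by the winding of geodesics about cusps. For mapping class groups, Gadre \cite{Gad} used the fact that a long Dehn twist has polynomially small Lebesgue measure but, by a theorem of Maher, exponentially small harmonic measure. That contrast is also our starting point. Gadre, Maher and Tiozzo \cite{GMT} extended singularity to distributions with finite first moment in the word metric; Corollary~\ref{moment} strengthens their conclusion. In the other direction, Eskin and Rafi \cite{ER}, completing a project begun with Mirzakhani, realized Lebesgue measure as the harmonic measure of a walk with an exponential Teichm\"uller moment. We use their theorem only for sharpness. Kim and Zimmer \cite{KZ} prove singularity to Patterson--Sullivan measures for a class of subgroups of $G$. For cocompact Fuchsian groups, singularity was established by B\'enard \cite{Ben} and by Kosenko and Tiozzo \cite{KT}.

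The plan of deriving a uniform dimension gap from large deviations of digit frequencies is due to Kifer, Peres and Weiss \cite{KPW}, who treated continued fractions with independent digits. The use of Vorobets' cylinder theorem as a Dirichlet theorem on a Teichm\"uller disc follows Marchese, Trevi\~no and Weil \cite{MTW}.

\subsection{The $PSL(2,\Z)$ example:}
On the punctured torus, twists are continued fraction digits. The numbers with all digits at most $R$ form a set of codimension comparable to $1/R$ \cite{Hen}, which explains the rate. However, a walk with short steps also produces long digits, by twisting repeatedly. The exponential rate in Maher's theorem is not uniform in $\mu$, as one sees by putting almost all of the mass on one Dehn twist. We replace it by a uniform statement: apart from an exponentially small proportion, long twists made of short steps pass through one of boundedly many states. Such a mechanism cannot imitate the Lebesgue tail $1/n$ over many scales.

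\subsection{Outline of the paper:}
Sections~\ref{Teich} and~\ref{Projections} contain the geometric tools. In Section~\ref{Random} we define the frequency of long twists along a sample path. Section~\ref{Lebesgue} proves a large deviation estimate for the number of long twists under Lebesgue measure. Section~\ref{Harmonic} proves the uniform estimate for random walks. We construct $Z_R$ in Section~\ref{Singular} and prove sharpness in Section~\ref{Sharp}.

\section{Preliminaries from Teichm\"uller theory}\label{Teich}

The positive constants $c,C$ may change from line to line. They, and a large constant $M\ge1$ fixed in this section and the next, depend only on $\Sigma$ and our fixed choices. A curve is an isotopy class of essential non-peripheral simple closed curves.

\subsection{Lebesgue measure on $\pmf$:}
Choose finitely many curves $\gamma_j$ whose intersection numbers embed $\mf$ piecewise linearly in Euclidean space \cite{FLP}. Put $\|\xi\|=\sum_j i(\gamma_j,\xi)$ and identify $\pmf$ with $\{\|\xi\|=1\}$. Curves have norm at least $1$, and only finitely many have norm below a given bound. The metric
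\[
\rho(\xi,\xi')=\sum_j|i(\gamma_j,\xi)-i(\gamma_j,\xi')|
\]
on $\pmf$ is bi-Lipschitz to the metrics of the charts. Let $\Leb(E)$ be the Thurston measure of $\{s\xi:\xi\in E,\ 0\le s\le1\}$, normalized to total mass one. Balls of radius $r\le1$ have measure comparable to $r^{\dd}$. Intersection number is Lipschitz \cite{LS}: for $\theta\in\mf$ and $\xi,\xi'\in\pmf$,
\begin{equation}\label{lip}
i(\theta,\xi)\le M\|\theta\|,\qquad |i(\theta,\xi)-i(\theta,\xi')|\le M\|\theta\|\rho(\xi,\xi').
\end{equation}

Let $\ue\subset\pmf$ be the set of filling uniquely ergodic foliations. It has full Lebesgue measure \cite{Mas}. If $\xi\in\ue$ and $i(\theta,\xi)=0$, then $\theta$ is a multiple of $\xi$. A pair $\xi,\eta\in\mf$ that fills $\Sigma$ determines a quadratic differential $q(\xi,\eta)$ with vertical foliation $\xi$, horizontal foliation $\eta$ and area $i(\xi,\eta)$, and this correspondence is a homeomorphism \cite{GM}.

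\subsection{Contracted directions:}
The norm is comparable to the square root of extremal length on $X$. By Kerckhoff's formula \cite{Ker}, the maximum and minimum of $\|g\xi\|$ over $\pmf$ are therefore comparable to $e^{L(g)}$ and $e^{-L(g)}$. Choose $\theta_g\in\pmf$ minimizing $\|g^{-1}\theta\|$. Applying \eqref{lip} to $i(g^{-1}\theta_g,g^{-1}\xi)$ gives
\begin{equation}\label{expand}
\|g^{-1}\xi\|\ge c\,e^{L(g)}\,i(\theta_g,\xi)\qquad(\xi\in\mf).
\end{equation}

\begin{lemma}\label{converge}
Suppose $h_kX\to\xi\in\ue$. If $\theta_k\in\pmf$ and $\|h_k^{-1}\theta_k\|$ is bounded, then $\theta_k\to\xi$. In particular $\theta_{h_k}\to\xi$, and $h_k\gamma/\|h_k\gamma\|\to\xi$ for each curve $\gamma$.
\end{lemma}

\begin{proof}
The hyperbolic length of $\theta$ on $h_kX$ is comparable to $\|h_k^{-1}\theta\|$. After multiplication by suitable $\epsilon_k\to0$, these length functions converge to $i(\xi,\cdot)$ uniformly on $\pmf$. Hence every limit point $\theta$ of $(\theta_k)$ has $i(\xi,\theta)=0$.
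\end{proof}

\section{Subsurface projections}\label{Projections}

\subsection{Standard facts:}
Let $x,y,z$ be complete markings, points of $\ue$, or curves crossing $\alpha$. The number $d_\alpha(x,y)$ is the diameter of the union of the projections of $x$ and $y$ to the annular complex of $\alpha$ \cite{MM}. It is $G$-equivariant and obeys the triangle inequality, and $d_\alpha(x,x)<M$. For $M$ large, the following hold.

\begin{enumerate}
\item[(A1)] If $\alpha$ and $\beta$ cross, then $\min\{d_\alpha(\beta,x),d_\beta(\alpha,x)\}\le M$ whenever both are defined. This is Behrstock's inequality \cite{Beh}; it extends to foliations by approximating leaves by curves.
\item[(A2)] Algebraic intersection in the annular cover gives an equivariant signed twist $\tw_\alpha$ such that $|\tw_\alpha(x,y)|$ is within $M$ of $d_\alpha(x,y)$, and $\tw_\alpha(x,z)$ is within $M$ of $\tw_\alpha(x,y)+\tw_\alpha(y,z)$ \cite[Section 2.4]{MM}.
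\item[(A3)] Let $\xi,\eta$ represent distinct points of $\ue$. Let $A_\alpha$ be the area of the maximal flat cylinder of $q(\xi,\eta)$ with core $\alpha$, or $0$ if there is none. Then
\[
\left|d_\alpha(\xi,\eta)-\frac{A_\alpha}{i(\alpha,\xi)\,i(\alpha,\eta)}\right|\le M .
\]
Indeed, up to a bounded error all twisting occurs in the cylinder \cite[Section 4]{Raf}. There a vertical and a horizontal arc meet $(|x/y|+|y/x|)A_\alpha/(x^2+y^2)+O(1)$ times, where $(x,y)$ is the holonomy of the core.
\item[(A4)] The fixed points $\eta_1,\eta_2\in\ue$ of a pseudo-Anosov element, chosen once and for all, satisfy $d_\alpha(\bb,\eta_j)\le M$ for all $\alpha$, since its axis stays in a thick part \cite{Raf}.
\item[(A5)] The sum of those numbers $d_\alpha(\bb,g\bb)$ that are at least $M$ is at most $M|g|$. If $n\ge3$ and $d_\alpha(\bb,g\bb)\le n$ for all $\alpha$, then
\[
|g|\le M\frac{n}{\log n}\,(L(g)+1).
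\]
These follow from the distance formulas for $|g|$ \cite{MM} and for $L(g)$ \cite[Theorem 1.1]{Raf}. The second formula differs from the first by taking logarithms of the annular terms.
\item[(A6)] The set of curves is partitioned into finitely many \emph{colors}, permuted by $G$, such that distinct curves of the same color cross. This is due to Bestvina, Bromberg and Fujiwara \cite[Section 5]{BBF}; the colors may be taken to be the orbits of a normal subgroup of finite index. Let $\kappa$ be the number of colors.
\end{enumerate}

Since $A_\alpha\le i(\xi,\eta)$, fact (A3) gives, for all $\xi,\eta\in\ue$,
\begin{equation}\label{twist-int}
d_\alpha(\xi,\eta)\le M+\frac{i(\xi,\eta)}{i(\alpha,\xi)\,i(\alpha,\eta)} .
\end{equation}

\begin{lemma}\label{twist}
After increasing $M$, the following hold for all curves $\alpha$, all $\xi\in\ue$ and all $g\in G$.
\begin{enumerate}
\item $d_\alpha(\bb,\xi)\le M+M/(\|\alpha\|\,i(\alpha,\xi))$.
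\item $d_\alpha(\bb,g\bb)\le M+M/(\|\alpha\|\,i(\alpha,\theta_g))$.
\item If $h_kX\to\xi$, then $d_\alpha(h_k\bb,\xi)\le M$ for all large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\eta_1$ and $\eta_2$ fill, one of them has $i(\alpha,\eta_j)\ge c\|\alpha\|$. Now (A4) and \eqref{twist-int} give (1).

For (2), choose $j$ with $i(g^{-1}\alpha,\eta_j)\ge c\|g^{-1}\alpha\|$. By (A4) and (1),
\[
d_\alpha(\bb,g\bb)\le C+d_\alpha(\bb,g\eta_j)\le C+\frac{Ce^{L(g)}}{\|\alpha\|\,\|g^{-1}\alpha\|},
\]
and \eqref{expand} applies.

For (3), the number $i(h_k\eta_1,h_k\eta_2)$ is constant, so $\|h_k\eta_j\|\ge c$ for some $j=j(k)$. By Lemma~\ref{converge}, $h_k\eta_{j(k)}$ converges projectively to $\xi$. Apply \eqref{twist-int} and (A4).
\end{proof}

The constant $M$ is now fixed.

\subsection{Counting long twists:}
For $\xi\in\ue$, $n\ge2M$ and $t\ge0$, put
\[
N_n(\xi,t)=\#\{\alpha: d_\alpha(\bb,\xi)\ge n,\ i(\alpha,\xi)\ge e^{-t}\}.
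\]
By Lemma~\ref{twist}(1), the curves counted satisfy $\|\alpha\|\,i(\alpha,\xi)\le1$, and hence $\|\alpha\|\le e^t$.

\begin{lemma}\label{stable}
If $n\ge4M$, $\xi,\xi'\in\ue$ and $\rho(\xi,\xi')\le e^{-2t}/(2M)$, then $N_n(\xi,t)\le N_{n/2}(\xi',t+1)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be counted by $N_n(\xi,t)$. By \eqref{lip}, $i(\alpha,\xi')\ge e^{-t}/2$ and $i(\xi,\xi')\le e^{-2t}/2$. So \eqref{twist-int} gives $d_\alpha(\xi,\xi')\le M+1\le n/2$.
\end{proof}

\subsection{Two consequences of Behrstock's inequality:}

\begin{lemma}\label{three}
Given three markings or points of $\ue$, there are at most $\kappa$ curves $\alpha$ for which all three pairwise distances $d_\alpha$ exceed $2M$.
\end{lemma}

\begin{proof}
Let $\alpha\ne\beta$ have the same color. Each of the three points $x$ satisfies $d_\alpha(\beta,x)\le M$ or $d_\beta(\alpha,x)\le M$. Two of them satisfy the same inequality. So $\alpha$ and $\beta$ cannot both have the stated property.
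\end{proof}

Given $R\ge10M$, say that $\beta$ \emph{screens} $\alpha$ from a marking $y$ if $\beta\ne\alpha$ has the color of $\alpha$ and $d_\beta(y,\alpha)\ge2R$. If there is no such $\beta$, then $\alpha$ is \emph{exposed} at $y$. These notions are $G$-equivariant.

\begin{lemma}\label{exposed}
Let $y_0,\dots,y_m$ be markings with $d_\beta(y_j,y_{j+1})<R$ for all $\beta$ and $j$. If $d_\alpha(y_0,y_m)>2M$, then $\alpha$ is exposed at some $y_j$.
\end{lemma}

\begin{proof}
Suppose that for each $j$ a curve $\beta_j$ screens $\alpha$ from $y_j$. Let $J_j\subset[0,m]$ be the largest interval of indices $l$, containing $j$, on which $d_{\beta_j}(y_l,\alpha)\ge R$. It contains the neighbors of $j$.

We first show that if $j\in J_k$ and $k\in J_j$, then one of these intervals contains the other. They are equal if $\beta_j=\beta_k$. Otherwise, by (A1) and symmetry, we may assume $d_{\beta_k}(\beta_j,\alpha)\le M$. For $l\in J_k$ we get $d_{\beta_k}(\beta_j,y_l)\ge R-M>M$, and so $d_{\beta_j}(\beta_k,y_l)\le M$. This includes $l=j$. Hence $d_{\beta_j}(y_l,\alpha)\ge2R-2M\ge R$ for all $l\in J_k$, and $J_k\subset J_j$.

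Next, every interval $[a,b]\subset[0,m]$ contains an index $j$ with $J_j\supset[a-1,b+1]\cap[0,m]$. This is clear if $a=b$. In general, by induction on $b-a$, take such an index $j$ for $[a,b-1]$ and then such an index $k$ for $[j+1,b]$. Then $k\in J_j$ and $j\in J_k$, and the larger of $J_j,J_k$ has the required property.

Applying this to $[0,m]$, we find one curve $\beta$ with $d_\beta(y_l,\alpha)>M$ for every $l$. By (A1), $d_\alpha(\beta,y_l)\le M$ for every $l$, so $d_\alpha(y_0,y_m)\le2M$.
\end{proof}

\section{Random walks}\label{Random}

Let $\mu$ be non-elementary and let $(g_k)_{k\in\Z}$ be independent with law $\mu$. Define $\omega_0=1$ and $\omega_k=\omega_{k-1}g_k$ for all $k\in\Z$, and put $\bb_k=\omega_k\bb$. The shift $\sigma$ of the increments is ergodic, and $\omega_k\circ\sigma=\omega_1^{-1}\omega_{k+1}$. The drift $\ell$ is finite exactly when $\E L(g_1)<\infty$, and then $L(\omega_k)/k\to\ell$ almost surely. It is positive because the support generates a non-amenable group and $GX$ has at most exponential growth.

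\begin{theorem}[Kaimanovich--Masur \cite{KM}; see \cite{FM} for punctures]
Almost surely $\omega_kX$ converges to points $\xi^\pm\in\ue$ as $k\to\pm\infty$. The laws of $\xi^\pm$ have no atoms. The law $\nu$ of $\xi^+$ is the unique $\mu$-stationary probability measure on $\pmf$.
\end{theorem}

The two limits are independent, and therefore almost surely distinct.

\begin{lemma}\label{transverse}
For each $\epsilon>0$ there are $\delta>0$ and $k_0$, depending on $\mu$, such that for every $\theta\in\pmf$ and either sign,
\[
\P\big(i(\theta,\xi^\pm)\ge\delta,\text{ and } i(\theta,\theta_{\omega_{\pm k}})\ge\delta\text{ for all }k\ge k_0\big)\ge1-\epsilon .
\]
\end{lemma}

\begin{proof}
The zero set of $i(\theta,\cdot)$ contains at most one point of $\ue$. By compactness of $\pmf$ and the absence of atoms, $\sup_\theta\P(i(\theta,\xi^\pm)\le2\delta)\to0$ as $\delta\to0$. Now use \eqref{lip} and the almost sure convergence $\theta_{\omega_{\pm k}}\to\xi^\pm$.
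\end{proof}

\subsection{Teichm\"uller time along a sample path:}
Put $t_k=-\log\|\omega_k^{-1}\xi^+\|$. Then $t_{k+j}=t_k+t_j\circ\sigma^k$ and $|t_k|\le L(\omega_k)+C$.

\begin{lemma}\label{clock}
Almost surely $\frac1k\max_{0\le j\le k}t_j\to\ell$, whether or not $\ell$ is finite.
\end{lemma}

\begin{proof}
For $k\ge1$, the point $\xi_k=\xi^+\circ\sigma^k$ has law $\nu$ and is independent of $\omega_k$. By \eqref{expand},
\begin{equation}\label{tk}
t_k=\log\|\omega_k\xi_k\|\ge L(\omega_k)+\log i(\theta_{\omega_k^{-1}},\xi_k)-C .
\end{equation}
By Lemma~\ref{transverse}, the variables $t_k-L(\omega_k)$ form a tight family. If $\ell<\infty$, the ergodic theorem shows that $t_k/k$ converges almost surely, and tightness identifies the limit as $\ell$.

Suppose $\ell=\infty$, and put $t_k^*=\sup_{-\infty<j\le k}t_j$. By \eqref{expand} we also have $t_j\le C-\log i(\theta_{\omega_j},\xi^+)$. So $t_0^*$ is almost surely finite. Apply Lemma~\ref{transverse} to the past with $\theta=\xi^+$, and bound the remaining $k_0$ terms by $L(\omega_j)+C$. We get a constant $B$ such that $t_0^*\le B$ with probability at least $1/2$ conditionally on $(g_k)_{k\ge1}$. By \eqref{tk}, we may also arrange that $t_1\ge L(g_1)-B$ with probability at least $1/2$ conditionally on $g_1$. Hence
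\[
\E(t_1-t_0^*)^+\ge\tfrac14\E(L(g_1)-2B)^+=\infty .
\]
Since $t_{k+1}^*-t_k^*=(t_1-t_0^*)^+\circ\sigma^k$, the ergodic theorem gives $t_k^*/k\to\infty$.
\end{proof}

\subsection{Frequencies:}
A \emph{family} is a random set $\cF$ of curves with $\cF\circ\sigma=\omega_1^{-1}\cF$. An \emph{anchor} for it is a random map $T:\cF\to\Z$ with $(T\circ\sigma)(\omega_1^{-1}\alpha)=T(\alpha)-1$. The \emph{frequency} of a family with an anchor is $\E\#\{\alpha\in\cF:T(\alpha)=0\}$. It does not depend on the anchor, because for a second anchor $T'$, stationarity gives
\[
\E\#\{T=0\}=\sum_k\E\#\{T=0,\ T'=k\}=\sum_k\E\#\{T=-k,\ T'=0\}=\E\#\{T'=0\}.
\]
Frequency is therefore monotone and additive. By the ergodic theorem, it is the almost sure limit of $\frac1k\#\{\alpha\in\cF:0<T(\alpha)\le k\}$.

For $n\ge10M$, let $\cF_n=\{\alpha:d_\alpha(\xi^-,\xi^+)\ge n\}$. By Lemma~\ref{twist}(3), an anchor is given by
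\[
T(\alpha)=\min\{k\in\Z:d_\alpha(\xi^-,\bb_k)>4M\}.
\]
Let $\Phi(n)\in[0,\infty]$ be the frequency of $\cF_n$.

\begin{proposition}\label{count}
Let $n\ge20M$. Almost surely,
\[
\limsup_{t\to\infty}\frac{N_n(\xi^+,t)}t\le\frac{\Phi(n/2)}\ell\ \text{ if }\Phi(n/2)<\infty,
\qquad
\liminf_{t\to\infty}\frac{N_n(\xi^+,t)}t\ge\frac{\Phi(2n)}\ell\ \text{ if }\ell<\infty .
\]
\end{proposition}

\begin{proof}
Consider the curves with $d_\alpha(\bb,\xi^+)\ge n$. They satisfy $\|\alpha\|\,i(\alpha,\xi^+)\le1$, so their normalizations can accumulate only at $\xi^+$. Recall that $i(\xi^+,\xi^-)>0$ and that $\theta_{\omega_k}\to\xi^-$ as $k\to-\infty$. By Lemma~\ref{twist}(1) and (2), all but finitely many of these curves have $d_\alpha(\bb,\xi^-)\le2M$ and $d_\alpha(\bb,\bb_k)\le2M$ for every $k\le0$. Here (A5) takes care of any finite set of values of $k$. Such curves belong to $\cF_{n/2}$ and have $T(\alpha)>0$.

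Suppose in addition that $i(\alpha,\xi^+)\ge e^{-t}$ and $t\le t_j$. Lemma~\ref{twist}(1), applied to $\omega_j^{-1}\alpha$ and the normalization of $\omega_j^{-1}\xi^+$, gives $d_\alpha(\bb_j,\xi^+)\le2M$. So $T(\alpha)\le j$. Thus, with an error independent of $t$ and $k$,
\[
N_n(\xi^+,t)\le\#\{\alpha\in\cF_{n/2}:0<T(\alpha)\le k\}+O(1)\qquad\text{if }t\le\max_{0\le j\le k}t_j .
\]
Lemma~\ref{clock} gives the first inequality.

For the second, let $\cF^B$ consist of those $\alpha\in\cF_{2n}$ with $i(\alpha,\xi^+)\ge\exp(-B-t_{T(\alpha)})$. This is a family, and its frequency increases to $\Phi(2n)$ as $B\to\infty$. If $\alpha\in\cF^B$ and $0<T(\alpha)\le k$, then $d_\alpha(\xi^-,\bb)\le4M$. Hence $\alpha$ is counted by $N_n(\xi^+,t)$ whenever $t\ge B+\max_{0\le j\le k}t_j$. Apply Lemma~\ref{clock} and let $B\to\infty$.
\end{proof}

\section{The Lebesgue measure estimate}\label{Lebesgue}

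\begin{proposition}\label{LD}
There are integers $\Lambda\ge1$ and $n_0\ge20M$, and $c>0$, such that for each real $n\ge n_0$ and all $t$ large enough in terms of $n$,
\[
\Leb\Big\{\xi\in\ue:\ N_n(\xi,t)\notin\Big[\frac t{\Lambda n},\frac{\Lambda t}n\Big]\Big\}\le e^{-ct/n}.
\]
\end{proposition}

The proof occupies this section. No constant in it depends on $n$.

\subsection{Reduction to horocycles:}
Cover $\pmf$ by two compact sets, one missing $\eta_1$ and the other missing $\eta_2$. It suffices to treat one of them, say $K$, missing $\eta\in\{\eta_1,\eta_2\}$. Let $u_s$ act on holonomy by $(x,y)\mapsto(x+sy,y)$. The formula $q(\xi_s,\eta)=u_sq(\xi,\eta)$ defines a flow on $\{\xi\in\mf:i(\xi,\eta)>0\}$.

This flow preserves Thurston measure. Indeed, $u_s$ preserves the horizontal foliation and the Masur--Veech measure, which is the product of two Thurston measures \cite{Mas}. So for a continuous compactly supported function $\varphi$ of quadratic differentials, the integrals of $\varphi(q(\xi,\eta'))$ and $\varphi(u_sq(\xi,\eta'))$ over $\xi$ agree for almost every $\eta'$. Both are continuous in $\eta'$, so they agree at $\eta$.

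Let $\Omega$ be the compact set of $\xi\in\mf$ that project to $K$ and have $1/2\le i(\xi,\eta)\le1$. Let $\Omega'=\{\xi_s:\xi\in\Omega,\ -1\le s\le0\}$. By invariance and Fubini's theorem, a Borel set $E\subset K$ satisfies
\[
\Leb(E)\le C\sup_{\xi\in\Omega'}\big|\{s\in[0,1]:\xi_s/\|\xi_s\|\in E\}\big| .
\]
So we fix $\xi\in\Omega'$ and estimate measures of sets of $s\in[0,1]$, uniformly in $\xi$. We write $N(s)=N_n(\xi_s/\|\xi_s\|,t)$, and assertions about $N(s)$ concern only those $s$ for which $\xi_s$ represents a point of $\ue$.

\subsection{Cylinders:}
Let $\alpha$ be the core of a maximal cylinder of $q(\xi,\eta)$, with area $A_\alpha\le1$ and holonomy $\pm(x_\alpha,y_\alpha)$, where $y_\alpha=i(\alpha,\eta)>0$. Put $\zeta_\alpha=-x_\alpha/y_\alpha$ and $r_\alpha=A_\alpha/y_\alpha^2$. By (A3) and (A4),
\begin{equation}\label{horo}
i(\alpha,\xi_s)=\sqrt{A_\alpha/r_\alpha}\;|s-\zeta_\alpha|,\qquad
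\left|d_\alpha(\bb,\xi_s)-\frac{r_\alpha}{|s-\zeta_\alpha|}\right|\le2M .
\end{equation}
Curves without a cylinder have $d_\alpha(\bb,\xi_s)\le2M$. For real $s$ and $v>0$, the modulus of the cylinder on $\operatorname{diag}(v^{-1/2},v^{1/2})\,u_sq(\xi,\eta)$ is
\[
m_\alpha(s,v)=\frac{r_\alpha v}{(s-\zeta_\alpha)^2+v^2}.
\]
There is a constant $D>1$ for which the following hold.
\begin{enumerate}
\item[(P1)] At each $(s,v)$, at most $\kappa$ cylinders have $m_\alpha>1$.
\item[(P2)] An interval of length $r/2$ contains $\zeta_\alpha$ for at most $\kappa$ cylinders with $r_\alpha\ge r$.
\item[(P3)] At each $(s,v)$, some cylinder has $A_\alpha\ge1/D$ and $m_\alpha\ge1/D$.
\item[(P4)] $m_\alpha(s,1)\le D$ for all $\alpha$ and all $s\in[0,1]$.
\end{enumerate}
If two cylinders cross, the circumference of each is at least the height of the other, so the product of their moduli is at most $1$. With (A6), this proves (P1). Evaluating (P1) at the midpoint of the interval with $v=r/4$ gives (P2). Property (P4) follows from compactness.

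For (P3) we use a theorem of Vorobets \cite[Theorem 1.3]{Vor}: a translation surface of area $S$, whose singular and marked points have total angle $2\pi k$, has a cylinder of circumference at most $2^{2^{4k}}\sqrt S$ and area at least $S/k$. Apply it to a component of the orientation double cover, with the preimages of punctures marked. The cylinder obtained projects injectively. We call cylinders with $A_\alpha\ge1/D$ \emph{fat}.

From (P2), if $I$ is an interval and $r\le|I|$, then
\begin{equation}\label{sep}
\#\{\alpha:r_\alpha\ge r,\ \operatorname{dist}(\zeta_\alpha,I)\le|I|\}\le7\kappa|I|/r .
\end{equation}

Let $\lambda$ be a large integer, to be chosen comparable to $n$, and put $p=(\log\lambda)/\lambda$. Let $\cI_b$ be the partition of $[0,1]$ into intervals of length $\lambda^{-b}$. A cylinder has \emph{generation} $b\ge0$ if $\lambda^{-b-1}<r_\alpha\le\lambda^{-b}$. Its \emph{target} is the interval $\{s:|s-\zeta_\alpha|\le r_\alpha/(4\lambda)\}$. By (P2), each point lies in at most $\kappa$ targets of any one generation.

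\subsection{Too many twists:}
Take $\lambda=\lfloor n/8\rfloor$ and $B=\lceil3t/\log\lambda\rceil$. If $\alpha$ is counted by $N(s)$, then \eqref{horo} shows that $s$ lies in its target and that $r_\alpha\ge i(\alpha,\xi_s)^2\ge ce^{-2t}$. If also $r_\alpha>1$, then $i(\alpha,\eta)<1$, while $i(\alpha,\xi_s)\le C$ by Lemma~\ref{twist}(1). Since $(\xi_s,\eta)$ ranges over a compact set of filling pairs, the number of such curves is bounded. Thus for large $t$,
\[
N(s)\le C+\kappa\sum_{b<B}\one_{U_b}(s),
\]
where $U_b$ is the union of the intervals of $\cI_{b+2}$ that meet a target of generation $b$.

Each cylinder of generation $b$ contributes length at most $3r_\alpha/\lambda$ to $U_b$. Summing \eqref{sep} over the $O(\log\lambda)$ dyadic ranges of $r_\alpha$, we get $|U_b\cap I|\le C_0p|I|$ for every $I\in\cI_b$. Conditioning successively, for the indices $b<B$ of either parity we obtain
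\[
\int_0^1\exp\Big(\sum_b\one_{U_b}\Big)\,ds\le e^{2C_0pB}.
\]
By Markov's inequality, $\sum_{b<B}\one_{U_b}\le2(2C_0+1)pB$ outside a set of measure $2e^{-pB}$. Since $pB$ is comparable to $t/n$, this is the upper half of Proposition~\ref{LD}.

\subsection{An averaging inequality:}
For the lower half we must control the time spent deep inside cylinders. We use an integral inequality of the kind found in \cite{EM,Ath}. Put
\[
f(s,v)=\max\{1,\ \sup_\alpha m_\alpha(s,v)^{1/4}\},
\]
and let $f(I)=f(s_I,|I|)$ for an interval $I$ with midpoint $s_I$.

\begin{lemma}\label{average}
If $v\le|I|/8$, then $\frac1{|I|}\int_If(s,v)\,ds\le C_1+C_1(v/|I|)^{1/4}f(I)$.
\end{lemma}

\begin{proof}
Only (P1) and (P2) are used, so we may rescale to $|I|=1$. Bound $f$ by $1+\sum_\alpha m_\alpha^{1/4}\one_{m_\alpha>1}$. The inequality $m_\alpha(s,v)>1$ forces $r_\alpha>v$ and $|s-\zeta_\alpha|<\sqrt{r_\alpha v}$. As $m_\alpha\le r_\alpha v/(s-\zeta_\alpha)^2$, each cylinder contributes at most $4\sqrt{r_\alpha v}$ to the integral. By \eqref{sep} and a dyadic sum, those with $v<r_\alpha\le1$ contribute a bounded total.

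Now consider a contributing cylinder with $r_\alpha>1$, and put $\Delta=|s_I-\zeta_\alpha|$. By (P2), at most $4\kappa$ of these have $\Delta\le1$. If $\Delta>1$, then $r_\alpha v>\Delta^2/4$, so $m_\alpha(s_I,1)>1/(8v)\ge1$. By (P1), at most $\kappa$ are of this kind. Each of these $5\kappa$ cylinders contributes at most
\[
v^{1/4}f(I)\int_I\Big(\frac{\Delta^2+1}{(s-\zeta_\alpha)^2}\Big)^{1/4}ds\le Cv^{1/4}f(I).\qedhere
\]
\end{proof}

\subsection{Too few twists:}
Now take $\lambda=\lceil n\rceil$ and $B=\lfloor t/\log\lambda\rfloor$. Call $I\in\cI_b$ \emph{good} if $f(I)\le\lambda^{1/8}$, and \emph{bad} otherwise. The function $f(\cdot,v)$ varies by a factor at most $2$ on an interval of length $v$. By Lemma~\ref{average}, the average of $f(I')$ over the intervals $I'\in\cI_{b+1}$ in $I$ is therefore at most $4C_1f(I)$. If $I$ is bad, it is at most $4C_1\lambda^{-1/8}f(I)$.

Let $\beta(s)$ be the number of $b<B$ for which the interval of $\cI_b$ containing $s$ is bad. Iterating these bounds, and using $f\ge1$ and (P4), we get $\int_0^1\lambda^{\beta(s)/8}ds\le D(4C_1)^B$. For large $\lambda$ this yields
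\begin{equation}\label{bad}
|\{s:\beta(s)\ge B/2\}|\le De^{-B}.
\end{equation}

Let $W_\alpha=\{s:r_\alpha/(8\lambda)\le s-\zeta_\alpha\le r_\alpha/(4\lambda)\}$. Let $V_b$ be the union of the intervals of $\cI_{b+3}$ that lie in $W_\alpha$ for some fat cylinder of generation $b$. If $b<B$ and $s\in W_\alpha$ for such a cylinder, then \eqref{horo} gives $d_\alpha(\bb,\xi_s)\ge n$ and $i(\alpha,\xi_s)\ge e^{-t/2}/(8\lambda\sqrt D)$. So for large $t$,
\begin{equation}\label{lower}
N(s)\ge\sum_{b<B}\one_{V_b}(s).
\end{equation}

\begin{lemma}
If $\lambda$ is large and $I\in\cI_b$ is good, then $|V_b\cap I|\ge c_0p|I|$.
\end{lemma}

\begin{proof}
Put $H=(D+1)(8C_1)^4$ and let $2D|I|/\lambda\le v\le\lambda^{-3/4}|I|$. For large $\lambda$, Lemma~\ref{average} bounds the average of $f(\cdot,Hv)$ over $I$ by $2C_1$. So the set $S$ of points in the middle half of $I$ with $f(s,Hv)<8C_1$ has measure at least $|I|/4$.

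For $s\in S$, take a fat cylinder given by (P3) at $(s,v)$. Thus $(s-\zeta_\alpha)^2+v^2\le Dr_\alpha v$. If $r_\alpha\ge H^2v$, then $m_\alpha(s,Hv)\ge H/(D+1)$, contrary to $s\in S$. Hence
\[
v/D\le r_\alpha<H^2v,\qquad|s-\zeta_\alpha|\le H\sqrt D\,v .
\]
At least $c|I|/v$ distinct cylinders arise as $s$ ranges over $S$. For large $\lambda$ they have generation $b$, and their intervals $W_\alpha$ lie in $I$. The lengths of these intervals sum to at least $c|I|/\lambda$.

Let $v$ run through a geometric progression of ratio $DH^2$. This gives $c\log\lambda$ disjoint collections of cylinders. The intervals $W_\alpha$ overlap at most $\kappa$ times, and $V_b$ covers at least half of each once $\lambda\ge32$.
\end{proof}

On a good interval, the average of $\exp(-\one_{V_b})$ is at most $e^{-c_0p/2}$. Let $\chi_b$ be the indicator function of the union of the good intervals of $\cI_b$. Summing over the $b<B$ in one residue class modulo $3$, and conditioning successively, gives
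\[
\int_0^1\exp\Big(\sum_b\big(\tfrac12c_0p\,\chi_b-\one_{V_b}\big)\Big)\,ds\le1 .
\]
If $\beta(s)<B/2$ and $\sum_{b<B}\one_{V_b}(s)\le c_0pB/24$, then the exponent is at least $c_0pB/24$ for one of the three classes. By \eqref{bad} and \eqref{lower}, we have $N(s)\ge c_0pB/24$ outside a set of measure $De^{-B}+3e^{-c_0pB/24}$. As $pB$ is comparable to $t/n$ and $p\le1$, Proposition~\ref{LD} is proved. \qed

\section{The harmonic measure estimate}\label{Harmonic}

The constants in the next proposition do not depend on $\mu$. This is the source of the uniformity in the main theorems.

\begin{proposition}\label{core}
Let $\mu$ be non-elementary, $R\ge10M$ and $\tau(R)<\infty$. Then $\Phi(60R)<\infty$. Moreover, there is a measure $\Pi$ on $[0,\infty)$, of total mass at most $6\kappa$, such that for all $n\ge240R$ and $Q\ge1$,
\[
\Phi(n)-\Phi(Qn)\le2(\kappa+1)\tau(R)+\Phi(n/4)\Big(12\cdot2^{-n/(60R)}+\Pi\big([n/4,Qn]\big)\Big).
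\]
\end{proposition}

\subsection{Sticky and loose curves:}
Let $\gamma$ be exposed at $\bb$. Call it \emph{sticky} if
\[
\nu\{\xi:d_\gamma(\bb,\xi)\ge3R\}>1/3,
\]
and \emph{loose} otherwise. A curve $\alpha$ is sticky or loose \emph{at time $k$} if $\omega_k^{-1}\alpha$ is sticky or loose.

\begin{lemma}\label{few}
There are at most $3\kappa$ sticky curves.
\end{lemma}

\begin{proof}
Let $\gamma\ne\gamma'$ have the same color and be exposed at $\bb$. If both $d_\gamma(\bb,\xi)$ and $d_{\gamma'}(\bb,\xi)$ were at least $3R$, then both $d_\gamma(\gamma',\xi)$ and $d_{\gamma'}(\gamma,\xi)$ would exceed $R$. This contradicts (A1). So within one color, the sets in the definition are disjoint.
\end{proof}

For a sticky $\gamma$ and a sign $\varepsilon$, put $Y_{\gamma,\varepsilon}=\varepsilon\tw_\gamma(\bb,\xi^+)$. Let $\Pi_{\gamma,\varepsilon}$ be its law conditioned on $Y_{\gamma,\varepsilon}\ge0$, or the zero measure if that event is null. We take $\Pi=\sum_{\gamma,\varepsilon}\Pi_{\gamma,\varepsilon}$.

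\subsection{Proof of Proposition~\ref{core}:}
Fix a sign $\varepsilon$, and for now let $n\ge60R$. For any curve $\alpha$, put $p_k=p_k(\alpha)=\varepsilon\tw_\alpha(\xi^-,\bb_k)$. It depends only on the increments up to time $k$. By (A2), $|p_k-p_j|$ is within $2M$ of $d_\alpha(\bb_j,\bb_k)$. By Lemma~\ref{twist}(3), $p_k\le2M$ for $k$ near $-\infty$.

Let $\cF$ be the family of $\alpha\in\cF_n$ with $\varepsilon\tw_\alpha(\xi^-,\xi^+)>0$. For these curves, $p_k\ge n-4M$ for $k$ near $+\infty$. Put $W=[n/3,2n/3]$. If $\alpha\in\cF$ and $p_k\in W$, then $\xi^-,\bb_k,\xi^+$ are pairwise more than $2M$ apart in $d_\alpha$. By Lemma~\ref{three},
\begin{equation}\label{active}
\#\{\alpha\in\cF:p_k(\alpha)\in W\}\le\kappa\qquad\text{for every }k .
\end{equation}
We cover $\cF$ by four subfamilies.

\subsubsection*{Case 1: $d_\alpha(\bb_k,\bb_{k+1})\ge R$ for some $k$}
Anchor at the first such $k$. The frequency is at most $\tau(R)$.

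Outside this case we have $|p_{k+1}-p_k|<2R$ for all $k$, so $p_k$ visits $W$. Anchoring at the first visit and using \eqref{active}, we see that $\cF$ has frequency at most $\tau(R)+\kappa$. Hence $\Phi(60R)<\infty$. From now on $n\ge240R$.

\subsubsection*{Case 2: for some $k$ and some curve $\beta$, $p_k(\alpha)\in W$ and $d_\beta(\bb_k,\bb_{k+1})\ge R$}
Anchor at the first such $k$. By \eqref{active}, the frequency is at most $\kappa\tau(R)$.

\subsubsection*{Case 3: $\alpha$ is sticky at some time $k$ with $p_k\in W$}
For an arbitrary curve $\alpha$, let $S(\alpha)$ be the first such time, or $\infty$ if there is none. If $S(\gamma)=0$, then $\gamma$ is sticky. This event depends only on the increments up to time $0$, so it is independent of $Y_{\gamma,\varepsilon}$.

If $S(\gamma)=0$ and $Y_{\gamma,\varepsilon}\ge0$, then $d_\gamma(\xi^-,\xi^+)\ge n/3-2M\ge n/4$. Since $S$ is an anchor for the subfamily of $\cF_{n/4}$ on which it is finite,
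\[
\P(S(\gamma)=0)\,\P(Y_{\gamma,\varepsilon}\ge0)\le\Phi(n/4).
\]
If $S(\gamma)=0$ and $\gamma\in\cF\setminus\cF_{Qn}$, then $Y_{\gamma,\varepsilon}\in[n/4,Qn]$ by (A2). So the curves of Case 3 that are not in $\cF_{Qn}$ have frequency at most
\[
\sum_{\gamma\text{ sticky}}\P(S(\gamma)=0)\,\P\big(Y_{\gamma,\varepsilon}\in[n/4,Qn]\big)\le\Phi(n/4)\sum_{\gamma\text{ sticky}}\Pi_{\gamma,\varepsilon}\big([n/4,Qn]\big).
\]

\subsubsection*{Case 4: none of the above}
Put $J=\lfloor n/(60R)\rfloor-1$ and $l_j=n/3+20Rj$ for $0\le j\le J$. The intervals $[l_j,l_j+6R]$ lie in $W$. Let $b$ be the first time with $p_b>l_j+6R$, and let $a$ be the last earlier time with $p_a<l_j$. Then $p_k\in[l_j,l_j+6R]$ for $a<k<b$. Also $p_{a+1}<l_j+2R$ and $p_{b-1}>l_j+4R$, so $d_\alpha(\bb_{a+1},\bb_{b-1})>2M$.

Since we are not in Case 2, Lemma~\ref{exposed} applies to $\bb_{a+1},\dots,\bb_{b-1}$. It gives a time $k_j\in(a,b)$ at which $\alpha$ is exposed. Since we are not in Case 3, $\alpha$ is loose at that time. By construction,
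\[
k_0<k_1<\dots<k_J,\qquad d_\alpha(\bb_{k_j},\bb_{k_{j+1}})\ge14R-2M\ge12R .
\]

We now define stopping times for an arbitrary fixed curve $\alpha$. Let $S_0$ be the first $k$ at which $\alpha$ is loose and $p_k\ge n/3$. Let $S_{j+1}$ be the first $k>S_j$ at which $\alpha$ is loose and $d_\alpha(\bb_{S_j},\bb_k)\ge6R$. In Case 4 we have $S_j\le k_j$ for all $j\le J$. This follows by induction, because one of $\bb_{k_j}$ and $\bb_{k_{j+1}}$ is at distance at least $6R$ from $\bb_{S_j}$.

On $\{S_j<\infty\}$, looseness and the Markov property show that $d_\alpha(\bb_{S_j},\xi^+)<3R$ with probability at least $2/3$, conditionally on the increments up to time $S_j$. This inequality cannot hold for both $j$ and $j+1$. So if $\pi$ is the conditional probability that $S_{j+1}<\infty$, then $\frac23\pi\le\frac13$. Consequently
\[
\P(S_0=0,\ S_J<\infty)\le2^{-J}\,\P(S_0=0).
\]
If $S_0=0$ and $d_\alpha(\bb,\xi^+)<3R$, then $d_\alpha(\xi^-,\xi^+)\ge n/3-M-3R\ge n/4$. Hence $\P(S_0=0)\le\frac32\P(S_0=0,\ \alpha\in\cF_{n/4})$. Sum over $\alpha$, using $S_0$ as the anchor. The frequency of Case 4 is at most
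\[
\tfrac32\,2^{-J}\Phi(n/4)\le6\cdot2^{-n/(60R)}\Phi(n/4).
\]

Adding the four estimates for the two signs bounds the frequency of $\cF_n\setminus\cF_{Qn}$ as claimed. \qed

\section{The singular set}\label{Singular}

\subsection{Foliations with atypical twisting:}
For $n\ge2n_0$, let $E_n$ be the set of $\xi\in\ue$ for which
\[
\limsup_{t\to\infty}\frac{N_n(\xi,t)}t<\frac1{4\Lambda n}\qquad\text{or}\qquad\liminf_{t\to\infty}\frac{N_n(\xi,t)}t>\frac{4\Lambda}n .
\]

\begin{lemma}\label{dimension}
The packing dimension of $E_n$ is at most $\dd-c/n$.
\end{lemma}

\begin{proof}
For an integer $k$, let $E_{n,k}$ consist of the $\xi$ with $N_n(\xi,t)\notin[t/(4\Lambda n),4\Lambda t/n]$ for all $t\ge k$. These sets cover $E_n$. Let $t$ be large, and let $\xi'\in\ue$ lie within $r=e^{-2t}/(2M)$ of a point of $E_{n,k}\cap E_n$. Split $E_{n,k}$ further, if necessary, so that the same one of the two inequalities holds for all $t\ge k$; every point of $E_n$ lies in such a piece for some $k$. Lemma~\ref{stable} then gives
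\[
N_{2n}(\xi',t)\le\frac{t+1}{4\Lambda n}<\frac t{2\Lambda n}
\qquad\text{or}\qquad
N_{n/2}(\xi',t+1)\ge\frac{4\Lambda t}n>\frac{2\Lambda(t+1)}n .
\]
By Proposition~\ref{LD}, the $r$-neighborhood of each piece has Lebesgue measure $O(r^{c/n})$ as $r\to0$, with a smaller $c$. So each piece has upper box dimension at most $\dd-c/n$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}:}
Since $\tau$ is non-increasing, we may replace $R$ by a bounded multiple at the cost of changing $c$. So assume that $R\ge2n_0$ is an integer. Put $\Lambda_1=8\Lambda$, $Q=2\Lambda_1^2$ and $J=200\kappa\Lambda_1^2$. Choose an integer $K_0\ge60$ with $12\cdot2^{-K_0/15}\le1/(32\Lambda_1^2)$, and put $K=4K_0(8Q)^J$. Define
\[
Z_R=\bigcup\{E_n:\ 2n\in\Z,\ R\le n\le2KR\}.
\]
By Lemma~\ref{dimension}, its packing dimension is at most $\dd-c/R$.

Let $\tau(R)<\infty$. If $\ell=\infty$, then Propositions~\ref{core} and~\ref{count} show that $\xi^+\in E_{120R}$ almost surely. So suppose that $\ell<\infty$ and $\nu(Z_R)<1$. We must show that $\tau(R)\ge c\,\ell/R$.

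For each integer $n\in[60R,KR]$ we have
\begin{equation}\label{power}
\frac\ell{\Lambda_1n}\le\Phi(n)\le\frac{\Lambda_1\ell}n .
\end{equation}
Indeed, by Proposition~\ref{count}, failure of the first inequality gives $\nu(E_{2n})=1$, and failure of the second gives $\nu(E_{n/2})=1$.

As $n$ runs through the numbers $4K_0(8Q)^jR$ with $0\le j<J$, the intervals $[n/4,Qn]$ are disjoint and lie in $[60R,KR]$. One of them has $\Pi$-measure at most $6\kappa/J<1/(32\Lambda_1^2)$. For this $n$, Proposition~\ref{core} and \eqref{power} give
\[
\frac\ell{2\Lambda_1n}\le\Phi(n)-\Phi(Qn)\le2(\kappa+1)\tau(R)+\frac{4\Lambda_1\ell}n\cdot\frac1{16\Lambda_1^2}.
\]
Hence $\tau(R)\ge\ell/(8(\kappa+1)\Lambda_1KR)$. \qed

\subsection{Word length:}
By (A5), for $R\ge M$,
\begin{equation}\label{word}
\tau(R)\le\frac MR\sum_{|g|\ge R/M}\mu(g)|g| .
\end{equation}
If $\mu$ is supported on $\{|g|\le R\}$, then $\tau(2MR)=0$, and Theorem~\ref{main} gives the upper bound in Theorem~\ref{range}.

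\begin{proof}[Proof of Corollary~\ref{moment}]
A finite first moment gives $R\tau(R)\to0$ by \eqref{word}, so Theorem~\ref{main} applies for large $R$. A finite $p$-th moment gives $\tau(R)\le M^pm_p/R^p$. Since $\ell\le Cm_p$, we may take $R=C_p(m_p/\ell)^{1/(p-1)}\ge M$ with $C_p$ large.
\end{proof}

\section{Sharpness}\label{Sharp}

\begin{theorem}[Eskin--Rafi {\cite[Theorem 1.1]{ER}}]
There is a non-elementary distribution $\mu_0$ on $G$ whose harmonic measure is $\Leb$, and such that $\sum_g\mu_0(g)e^{aL(g)}<\infty$ for some $a>0$.
\end{theorem}

Their theorem allows any positive, continuous, homogeneous, piecewise smooth normalization on $\mf$, and so it applies to $\|\cdot\|$. It omits the once-punctured torus. That case follows from the four-punctured sphere, since the two surfaces have the same Teichm\"uller space and boundary, and the groups act through $PSL(2,\Z)$.

In this section the walk is driven by $\mu_0$, and constants may depend on $\mu_0$. We estimate the tail of $\mu_0$, show that the walk contracts $\pmf$ on average, and then truncate.

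\subsection{The tail:}

\begin{lemma}\label{tail}
For large $R$, the distribution $\mu_0$ satisfies $\tau(R)\le C/R$ and $\mu_0\{|g|>R\}\le C/R$.
\end{lemma}

\begin{proof}
The sets $E_n$ are Lebesgue null, so Proposition~\ref{count} gives $\Phi(2n)\le4\Lambda\ell/n$ for large $n$.

By Lemmas~\ref{twist} and~\ref{transverse}, there is $B$ such that for every curve $\alpha$, each of the events
\[
\{d_\alpha(\bb,\bb_k)\le B\text{ for all }k\le0\},\qquad\{d_\alpha(\bb,\xi^+)\le B\}
\]
has probability at least $1/2$. Here (A5) handles the times $-k_0<k\le0$. Condition on $g_1$, and let $d_\alpha(\bb,\bb_1)\ge4n$. By independence, with probability at least $1/4$ the first event occurs and $d_\alpha(\bb_1,\xi^+)\le B$. For large $n$ it follows that $\alpha\in\cF_{2n}$, and that $0$ is the first $k$ with $d_\alpha(\bb_k,\bb_{k+1})\ge4n$. Using that time as an anchor, we get $\tau(4n)\le4\Phi(2n)\le C/n$.

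The exponential moment gives $\mu_0\{L(g)>a^{-1}\log n\}\le C/n$. So outside a set of measure $C/n$, we have $L(g)\le a^{-1}\log n$ and $d_\alpha(\bb,g\bb)\le n$ for all $\alpha$. There $|g|\le Cn$ by (A5).
\end{proof}

Thus for $\mu_0$ the first term of \eqref{ineq} vanishes and the second is $O(1/R)$.

\subsection{Contraction on average:}
The next lemma adapts Le Page's argument for products of matrices \cite{LeP}. In place of linearity we use Mirzakhani's theorem that intersection with a curve is a convex function on the cone of weights of a train track \cite[Theorem A.1]{Mir}.

\begin{lemma}\label{contract}
There is $s>0$ such that $\E\,\rho(\omega_k\xi,\omega_k\xi')^s\le Ce^{-ck}$ for all $\xi,\xi'\in\pmf$ and $k\ge0$.
\end{lemma}

\begin{proof}
For $z=(\xi,\xi')$ off the diagonal of $\pmf^2$, put $F(g,z)=\log(\rho(g\xi,g\xi')/\rho(\xi,\xi'))$. Extend $F(g,\cdot)$ to the diagonal by upper limits. It is upper semicontinuous, and $F(gh,z)\le F(g,hz)+F(h,z)$. Applying \eqref{lip} to the curves $g^{\pm1}\gamma_j$ gives $|F(g,z)|\le2L(g)+C$. Put $h_k=g_k\cdots g_1$, which has the same law as $\omega_k$. Let $f_k=F(h_k,(\xi,\xi))$, where $\xi$ has law $\Leb$ and is independent of the walk.

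\emph{Step 1: $f_k\to-\infty$ almost surely.} The sequence $h_k^{-1}$ is the reflected walk, so $h_k^{-1}X$ converges to some $\zeta\in\ue$. By Lemma~\ref{converge}, for each $j$ the functions
\[
\varphi_{k,j}=i(h_k^{-1}\gamma_j,\cdot)/\|h_k^{-1}\gamma_j\|
\]
converge locally uniformly to $\varphi=i(\zeta,\cdot)$. They are convex on train track cones. Almost every $\xi$ is an interior point of a chart at which $\varphi$ is positive and differentiable. At such a point the subdifferentials of $\varphi_{k,j}$ shrink to the derivative of $\varphi$ \cite[Theorem 24.5]{Roc}. So the local Lipschitz constant at $\xi$ of each difference $\log\varphi_{k,j}-\log\varphi_{k,j'}$ tends to zero. The coordinates of the image under $h_k$ in $\pmf$ are $e^{\psi_j}/\sum_{j'}e^{\psi_{j'}}$, where $\psi_j$ is $\log\varphi_{k,j}$ plus a constant. They are uniformly Lipschitz functions of the differences $\psi_j-\psi_{j'}$. This proves the step.

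\emph{Step 2: $\E f_m\le-2$ for some $m$.} Since $\Leb$ is stationary, $(f_k)$ is an integrable subadditive cocycle over the measure preserving map that shifts the increments and sends $\xi$ to $g_1\xi$. The sets $A_N=\{f_k\le-1\text{ for all }k\ge N\}$ exhaust the space up to a null set. Almost every point of $A_N$ returns to $A_N$ with positive frequency. At its $jN$-th return time $k$, subadditivity gives $f_k\le-j$. So the limit of $f_k/k$ in Kingman's theorem is negative almost everywhere, and $\lim\E f_k/k<0$.

\emph{Step 3: $\sup_z\E F(h_N,z)\le-1$ for some $N$.} By \eqref{expand} and Lemma~\ref{transverse}, for every $\epsilon>0$ there is $\delta>0$ such that $\P(\|\omega_k\xi\|\ge\delta)\ge1-\epsilon$ for all $\xi\in\pmf$ and all large $k$. By Lemma~\ref{converge}, $\omega_k\xi$ therefore converges projectively to $\xi^+$ in probability, uniformly in $\xi$. Hence for any sequence $z_k\in\pmf^2$, the law of $h_kz_k$ converges to the copy of $\Leb$ on the diagonal.

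The function $\bar F(z)=\E F(h_m,z)$ is bounded and upper semicontinuous. By Step 2, $\sup_z\E\bar F(h_kz)\le-1$ for all large $k$. Since $\E F(h_{k+m},z)\le\E F(h_k,z)+\E\bar F(h_kz)$, the step follows.

Finally, the inequality $e^x\le1+x+x^2e^{|x|}$ and the exponential moment give $\sup_z\E e^{sF(h_N,z)}\le e^{-s/2}$ for small $s>0$. Iterating over independent blocks of length $N$ proves the lemma.
\end{proof}

\subsection{The lower bound in Theorem~\ref{range}:}
Let $\mu_R$ be $\mu_0$ conditioned on $\{|g|\le R\}$. For large $R$ it is non-elementary, and $\mu_R\le e^{C/R}\mu_0$ by Lemma~\ref{tail}. Let $\nu_R$ be its harmonic measure, and let $U$ be a ball of radius $r<1$. By stationarity, for every $k$,
\[
\nu_R(U)\le\sup_\xi\mu_R^{*k}\{g:g\xi\in U\}\le e^{Ck/R}\sup_\xi\P(\omega_k\xi\in U),
\]
where $\P$ still refers to $\mu_0$. Let $\xi'$ be independent of the walk with law $\Leb$, so that $\omega_k\xi'$ also has law $\Leb$. If $\omega_k\xi\in U$, then either $\omega_k\xi'$ lies in the concentric ball of radius $2r$, or $\rho(\omega_k\xi,\omega_k\xi')\ge r$. By Lemma~\ref{contract},
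\[
\nu_R(U)\le Ce^{Ck/R}\big(r^{\dd}+r^{-s}e^{-ck}\big).
\]
Taking $k=\lceil c^{-1}(\dd+s)\log(1/r)\rceil$ gives $\nu_R(U)\le Cr^{\dd-C/R}$. By the mass distribution principle, $\dim\nu_R\ge\dd-C/R$. This completes the proof of Theorem~\ref{range}. \qed

For $\mu_R$, at the scale $2MR$, the second term of \eqref{ineq} vanishes and the first is $O(1/R)$.

\subsection{Concluding remarks:}
The upper bound holds for packing dimension, and the lower bound holds for every set of positive $\nu_R$-measure. So Theorem~\ref{range} is true for the upper and lower versions of both Hausdorff and packing dimension. We have found the order of $\dd-\dd(R)$, but we do not know whether $R(\dd-\dd(R))$ converges. Our results compare $\nu$ with the Lebesgue class only. They do not settle the conjecture of Kaimanovich and Masur for Patterson--Sullivan measures of arbitrary subgroups, which is discussed in \cite{KZ}.

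\end{document}
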